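\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Lo}{\mathcal{L}}
\newcommand{\Bl}{\mathbf{B}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\e}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\begin{document}

\title[Gromov--Lawson-type necks]{Gromov--Lawson-type necks for sets of zero codimension two measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed set of zero $(n-2)$-dimensional Hausdorff measure in a Riemannian $n$-manifold can be pushed to infinity by enlarging the metric near the set, with an arbitrarily small loss of scalar curvature. If the set is compact, it also has arbitrarily small neighborhoods whose boundaries have arbitrarily large scalar curvature. For submanifolds of codimension at least three, constructions of this kind go back to Gromov--Lawson and Schoen--Yau. Our results need no regularity of the set, and both fail for sets of finite $(n-2)$-dimensional measure.
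\end{abstract}

\maketitle

\section{Introduction}

Around 1980 Schoen and Yau \cite{SY1} and Gromov and Lawson \cite{GL1} discovered that positive scalar curvature survives surgery in codimension at least three. The argument of \cite{GL1} rests on two facts about a compact submanifold $E$ of such codimension in a Riemannian manifold $(M^n,g)$. Thin tubes around $E$ have very large scalar curvature, and the metric near $E$ can be drawn out into a long neck while the scalar curvature stays positive. Gajer \cite{Ga} extended the construction to subcomplexes. In codimension two it fails.

It is natural to ask whether smoothness of $E$ plays any role here or only its size, and which size is then critical. For mean curvature the corresponding question was answered by Gromov \cite[Section 5]{Gr}: compact sets with $\Ha^{n-1}(E)=0$ have small neighborhoods with boundaries of large mean curvature. For scalar curvature the usual way to push an irregular set to infinity is a conformal change of the metric. On the sphere, this runs into the bound $\dim E\le (n-2)/2$ of Schoen and Yau \cite{SY3}. Surgery-type constructions along the singular sets of area minimizing hypersurfaces, which use the special geometry of those sets, are developed in \cite{CL,Lo}.

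Here we show that only size matters, and that the sharp condition in terms of Hausdorff measure is
\[\Ha^{n-2}(E)=0 .\]
If $g$ is complete and $E$ is any closed set with this property, then for every $\delta>0$ there is a complete metric $g'\ge g$ on $M\setminus E$, equal to $g$ outside a prescribed neighborhood of $E$, with $R_{g'}\ge R_g-\delta$ (Theorem~\ref{neck}). The inequality $g'\ge g$ ties this statement to the metric size of $E$, since without it one would be free to move $E$ first by a diffeomorphism. We also prove the scalar curvature counterpart of Gromov's theorem (Theorem~\ref{nbhd}). Unlike those of \cite{GL1}, our necks are not exact cylinders at infinity.

The classical necks are built from the distance to $E$, whose level sets have no useful curvature when $E$ is irregular. In Section~\ref{pde} we construct a substitute for the distance by solving a prescribed curvature equation for a graph over $M$. Given a cover of $E$ by balls of radii $r_i$, we prescribe a second mean curvature of order $r_i^{-2}$ on the $i$-th ball. This forces the graph to rise over $E$. The second mean curvature has a divergence structure, and the total source is of order $\sum r_i^{n-2}$. We deduce that the graph stays low away from $E$, however high it rises over $E$ (Theorem~\ref{spike}).

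The equation is a variant of the one for starshaped Weingarten hypersurfaces studied by Caffarelli, Nirenberg and Spruck \cite{CNS4}, and our gradient estimate follows Korevaar \cite{K}. The divergence structure goes back to Reilly \cite{Re}, and was used for prescribed curvature equations by Trudinger \cite{T}. The two main theorems are derived in Section~\ref{main}. For the second we extract a hypersurface of $M$ from a very tall graph, much as Schoen and Yau \cite{SY2} do with Jang's equation, and smooth it by Richberg's method \cite{Ri}.

Section~\ref{prelim} fixes the notation and collects some elementary facts.

\section{Notation and Preliminaries}\label{prelim}

Throughout, $n\ge3$, and $(M^n,g)$ is a smooth Riemannian manifold without boundary. We write $D$ for its connection, $d$ for its distance, $R_g$ for its scalar curvature and $\Bl_r(x)$ for its balls. Symmetric bilinear forms are identified with self-adjoint endomorphisms, using the metric under consideration. For a self-adjoint endomorphism $B$ of a Euclidean space we put
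\[S(B)=(\tr B)^2-|B|^2=2\sigma_2(B),\qquad \Gamma=\{B:\tr B>|B|\}=\{B:\tr B>0,\ S(B)>0\}.\]

\begin{remark}\label{algebra}
The set $\Gamma$ is an open convex cone. In dimension $n$,
\begin{equation}\label{shift}
S(B+\tau I)=S(B)+2(n-1)\tau\tr B+n(n-1)\tau^2 .
\end{equation}
If $e$ is a unit vector and $B'$ is the restriction of the form $B$ to $e^\perp$, then
\begin{equation}\label{block}
S(B)=S(B')+2B(e,e)\tr B'-2\big(|Be|^2-B(e,e)^2\big).
\end{equation}
For $B\in\Gamma$ the endomorphism $(\tr B)I-B$ is positive definite, that is, $\tr B'>0$ for all $e$. Hence adding a nonnegative form to $B\in\Gamma$ keeps it in $\Gamma$ and does not decrease $S$. Also, if $B\in\Gamma$ and $B(e,e)\le0$, then $B'\in\Gamma$.

The G\aa rding cone $\Gamma_3=\{\sigma_1,\sigma_2,\sigma_3>0\}$ is likewise open, convex and stable under the addition of nonnegative forms \cite[Section 1]{CNS3}. Since $\sigma_l(B+Ne\otimes e)=\sigma_l(B)+N\sigma_{l-1}(B')$, we have $B'\in\Gamma$ if and only if $B+Ne\otimes e\in\Gamma_3$ for some $N\ge0$.
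\end{remark}

For a smooth function $v$ on $M$ we set
\[W=\sqrt{1+|Dv|^2},\qquad X=\frac{Dv}{W},\qquad \gamma=g+dv^2,\qquad A=-DX .\]
Thus $\gamma$ is the induced metric of the graph $\{s=v(x)\}$ in $(\R\times M,ds^2+g)$, and $A$ is its shape operator for the upward normal. It is self-adjoint for $\gamma$, with $\gamma(A\,\cdot,\cdot)=-W^{-1}D^2v$. Norms of endomorphisms built from $A$ are taken with respect to $\gamma$.

\begin{definition}
Let $\tau>0$. We call $v$ \emph{$\tau$-admissible} if $A+\tau W^{-1}I\in\Gamma$ everywhere. Equivalently, the form $\tau\gamma-D^2v$ lies in $\Gamma$ with respect to $\gamma$.
\end{definition}

\begin{remark}\label{reduce}
If $v$ is $1$-admissible for the metric $\tau^2g$, then $v/\tau$ is $\tau$-admissible for $g$. By doubling a compact domain, one sees that every compact subset of $M$ has a neighborhood which embeds isometrically in a closed $n$-manifold. Constructions near a compact set can therefore be carried out on a closed manifold, one component at a time.
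\end{remark}

Until the end of Section~\ref{pde} we assume that $M$ is closed and connected, and that $-Kg\le\Ric\le Kg$ with $K\ge1$.

\begin{lemma}\label{min}
Let $w_0,w_1$ be $\tau$-admissible. For every small $\eta>0$ there is a $\tau$-admissible function $w$ with $\min\{w_0,w_1\}-\eta\le w\le\min\{w_0,w_1\}$, and with $w=\min\{w_0,w_1\}$ wherever $|w_0-w_1|\ge\eta$.
\end{lemma}

\begin{proof}
Let $\beta$ be smooth and convex, with $\beta(t)=\max\{t,0\}$ for $|t|\ge1$ and $\beta''>0$ on $(-1,1)$. Put $w=w_0-\eta\beta((w_0-w_1)/\eta)$. With $w_\theta=(1-\theta)w_0+\theta w_1$ for constant $\theta$ and $\xi=dw_0-dw_1$, the first two derivatives of $w$ at a point $x$ are
\begin{equation}\label{jet}
\big(dw_\theta,\ D^2w_\theta-N\xi\otimes\xi\big),
\end{equation}
where $\theta=\beta'$ and $N=\beta''/\eta$.

Regard now $(x,\theta)\in M\times[0,1]$ and $N\ge0$ as independent. If \eqref{jet} is admissible, it stays so for larger $N$ and nearby $(x,\theta)$. It is admissible with $N=0$ if $\theta\in\{0,1\}$, and also, by convexity of $\Gamma$, if $\xi(x)=0$. Suppose $\xi(x)\neq0$. On $\ker\xi$ the metric $\gamma_\theta=g+dw_\theta^2$ does not depend on $\theta$. So the trace of $\tau\gamma_\theta-D^2w_\theta$ on $\ker\xi$ is affine in $\theta$, and it is positive for $\theta=0,1$. By \eqref{block}, the jet \eqref{jet} is admissible for large $N$.

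By compactness there are $N_0$ and $\theta_0>0$ such that \eqref{jet} is admissible whenever $N\ge N_0$ or $\theta\notin[\theta_0,1-\theta_0]$. On the set where $\beta'\in[\theta_0,1-\theta_0]$ we have $\beta''/\eta\ge N_0$ for small $\eta$.
\end{proof}

\section{Prescribed Curvature and Flux}\label{pde}

The goal of this section is the following theorem. It is essential for Theorem~\ref{nbhd} that $U_0$ does not depend on $L$.

\begin{theorem}\label{spike}
There is $\mu=\mu(n,K)\in(0,\frac14]$ with the following property. Let $E\subset M$ be compact with $\Ha^{n-2}(E)=0$, let $U\supset E$ be open and let $\eta>0$. Then there is an open set $U_0\supset E$ such that for every $L\ge1$ there is a smooth function $v\ge0$ on $M$ with
\[A+(W^{-1}-\mu)I\in\Gamma,\qquad v\le\eta\ \text{ on }M\setminus U,\qquad v\ge L\ \text{ on }U_0 .\]
\end{theorem}

Let $0<\mu\le\frac14$, and write
\[P=A+W^{-1}I,\qquad H=\tr P,\qquad B=P-\mu I .\]
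Let $b\ge0$ be a smooth function on $M$. Let $\chi$ be smooth and nonincreasing, with $\chi(s)=1$ for $s\le L+1$ and $\chi(s)=0$ for $s\ge L+2$. We put
\[\psi(x,s)=n(n-1)(1-\mu)^2\,\omega(s)+b(x)\chi(s),\qquad \omega(s)=\frac{3+e^{-s}}{4},\]
so that $\psi>0$ and $\partial_s\psi<0$. We study the equation
\begin{equation}\label{eq}
\tr B=\big(|B|^2+\psi(x,v)\big)^{1/2}.
\end{equation}
It says that $B\in\Gamma$ and $S(B)=\psi$. Since $n|B|^2\ge(\tr B)^2$, a solution satisfies $\tr B\ge\frac{\sqrt3}{2}n(1-\mu)$. Therefore
\begin{equation}\label{Hlow}
H\ge\tfrac52,\qquad \tfrac23H\le\tr B\le H,\qquad |P|\le H .
\end{equation}
At a maximum of $v$ we have $B\ge(1-\mu)I$, so $\psi\ge n(n-1)(1-\mu)^2$. At a minimum the opposite inequalities hold. It follows that
\begin{equation}\label{C0}
0\le v\le L+2 .
\end{equation}

\subsection*{Existence}
For the derivative estimates we view the graph $\Sigma$ of a smooth solution in the cone
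\[\big(\R\times M,\ r^2(ds^2+g)\big),\qquad r=e^s .\]
The field $Z=\partial_s$ satisfies $\bar\nabla Z=I$, so the curvature tensor of the cone vanishes as soon as one of its arguments is $Z$. The shape operator of $\Sigma$ for the upward unit normal $\nu$ is $h=r^{-1}P$. In this subsection, norms and derivatives on $\Sigma$ refer to the metric induced by the cone. We set
\[\sH=\tr h,\quad \hat h=h-\mu r^{-1}I,\quad T=(\tr\hat h)I-\hat h,\quad \Lo=T^{ij}\nabla_i\nabla_j,\quad p=\langle Z,\nu\rangle=\frac rW .\]
Then $0<T\le2\sH I$. The equation reads $T\cdot\hat h=S(\hat h)=\Psi$, where $\Psi=r^{-2}\psi$ is a function on the cone.

Let $Z^\top=Z-p\nu$. We have $\nabla p=hZ^\top$ and $\nabla Z^\top=I-ph$. The curvature term in the Codazzi equation is $O(p)$ once it is contracted with $Z^\top$. Hence
\[\nabla^2p=\nabla_{Z^\top}h+h-ph^2+O(p).\]
Moreover $Z^\top(r^{-1})+r^{-1}=O(p)$, and
\[T\cdot(\nabla_{Z^\top}\hat h+\hat h)=\tfrac12Z^\top\Psi+\Psi=\tfrac12r^{-2}\partial_s\psi+O(p).\]
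As $\partial_s\psi<0$, and $\sH$ is bounded below by \eqref{Hlow}, we obtain
\begin{equation}\label{Lp}
\Lo p\le-p\,T\cdot h^2+Cp\,\sH .
\end{equation}
Here $C$ depends only on $g$ and on bounds for $v$, $\psi$ and $d\psi$ at the point in question.

\begin{lemma}[gradient estimate]\label{grad}
Let $\Theta\ge0$ be a smooth function on $M$. Every smooth solution of \eqref{eq} satisfies $W\le C$ on $\{v\le\Theta-1\}$. The constant depends only on $g$, $\Theta$ and the $C^1$ norm of $\psi$ on $\spt\Theta\times[0,\max\Theta]$.
\end{lemma}

\begin{proof}
Let $\phi=\Theta(x)-s$ and $\zeta=e^{\Lambda\phi}-1$, with $\Lambda\ge1$ to be chosen. We may assume that $\zeta/p$ has a positive maximum on $\Sigma$. We compute at a maximum point, where $0\le v<\Theta$. There
\[\nabla\zeta=\frac\zeta p\,hZ^\top,\qquad \Lo\zeta\le\frac\zeta p\,\Lo p\le Ce^{\Lambda\phi}\sH .\]
Since $0<T\cdot h=\Psi+\mu r^{-1}\tr T\le C\sH$, we also have $\Lo\phi=T\cdot\bar\nabla^2\phi-(T\cdot h)\nu(\phi)\ge-C\sH$. Thus
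\begin{equation}\label{kor}
\Lambda\, T(\nabla\phi,\nabla\phi)\le C\sH .
\end{equation}

Choose $p_0>0$ so that $\langle\nabla\phi,Z^\top\rangle=-1-p\,\nu(\phi)\le-\frac12$ whenever $p\le p_0$, and suppose that $p\le p_0$. In an orthonormal basis diagonalizing $h$ there is then an index $i$ with $\phi_iZ_i\le-\frac1{2n}$. In particular $|\phi_i|\ge 1/C$. Now $h_{ii}Z_i$ is a positive multiple of $\phi_i$, so $h_{ii}<0$ and $T_{ii}\ge\tr\hat h\ge\frac23\sH$. This contradicts \eqref{kor} if $\Lambda$ is fixed large enough.

So $p>p_0$ at the maximum, and $\zeta/p\le C$ on $\Sigma$. Where $\phi\ge1$ this bounds $W=r/p$.
\end{proof}

\begin{lemma}\label{exist}
For $\theta\in[0,1]$, equation \eqref{eq} with $\theta b$ in place of $b$ has a unique smooth solution $v_\theta$. The solution depends continuously on $\theta$ in $C^2(M)$, and $v_0=0$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $g$, $\mu$, $b$ and $\chi$, but not on $\theta$. By \eqref{C0} and Lemma~\ref{grad} with $\Theta=L+3$, solutions are bounded in $C^1$. So $p$ lies between two positive constants.

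Next we bound the curvature. Simons' identity $\Delta h=\nabla^2\sH+\sH h^2-|h|^2h+O(\sH)$ and the bound $\Delta r^{-1}=O(\sH)$ give
\[\Lo\sH\ge T\cdot\Delta\hat h-\sH\,T\cdot h^2+|h|^2\,T\cdot h-C\sH^2 .\]
Differentiating the equation twice, we find
\[T\cdot\Delta\hat h=\tfrac12\Delta\Psi+|\nabla\hat h|^2-|\nabla\tr\hat h|^2 .\]
The function $\tr\hat h$ is the norm of the pair $(\hat h,\sqrt\Psi)$, so $|\nabla\tr\hat h|^2\le|\nabla\hat h|^2+|\nabla\sqrt\Psi|^2$. Hence $T\cdot\Delta\hat h\ge-C\sH$. Furthermore $T\cdot h\ge\mu r^{-1}\tr T\ge \sH/C$ and $|h|^2\ge\sH^2/n$. Altogether
\[\Lo\sH\ge C^{-1}\sH^3-\sH\,T\cdot h^2-C\sH^2 .\]
At a maximum of $\sH/p$, on the other hand, \eqref{Lp} gives
\[\Lo\sH\le(\sH/p)\Lo p\le-\sH\,T\cdot h^2+C\sH^2 .\]
So $\sH\le C$ there, and hence everywhere. Thus solutions are bounded in $C^2$.

The operator $\tr B-(|B|^2+\psi)^{1/2}$ is smooth, and as a function of $-D^2v$ it is concave and strictly increasing. It is uniformly elliptic on bounded sets of $2$-jets. The Evans--Krylov theorem \cite[Theorem 17.14]{GT} bounds solutions of such an equation in $C^{2,\alpha}$ in terms of their $C^2$ norm, and Schauder theory then bounds all higher derivatives. Since $\partial_s\psi<0$, the linearized operator has the form $-a^{ij}D_iD_j+a^iD_i+a$ with $(a^{ij})>0$ and $a>0$, and so it is invertible. The continuity method, started at $v_0=0$, now gives existence.

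If $v,v'$ are solutions and $v-v'$ has a positive maximum, then $B[v]\ge B[v']$ at that point. Hence $\psi(x,v)\ge\psi(x,v')$, which is impossible. This proves uniqueness, and continuity in $\theta$ follows from the implicit function theorem.
\end{proof}

\subsection*{The flux estimate}
We return to the metric $g$, and all integrals are taken over $M$ with its volume measure. Consider the vector fields
\[Y_0=(\tr A)X-AX,\qquad Y=HX-PX=Y_0+(n-1)W^{-1}X ,\]
and put $Q=dv(Y)$. The $\gamma$-gradient of $v$ is $X/W$, so
\[Q=W^{-1}\gamma\big((HI-P)X,X\big)\ge0 .\]
We have
\[dv(X)=W|X|^2=W-W^{-1},\qquad dv(Y_0)=Q-(n-1)|X|^2,\qquad X(W^{-1})=dv(AX).\]
Since $Y_0=D_XX-(\dvg X)X$, commuting derivatives gives $\dvg Y_0=-S(A)+\Ric(X,X)$. Also
\[\dvg(W^{-1}X)=(W-2W^{-1})\tr A-Q+(n-1)|X|^2 .\]
Combining these with \eqref{shift}, we get\[\dvg Y=-S(P)+(n-1)(WH-Q)+\Ric(X,X)-(n-1)|X|^2 .\]
Let $k=k(v)$ be a Lipschitz function of $v$. Integrating the divergences of $kX$, $kY_0$ and $kY$, we obtain
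\begin{align}
\int kH&=\int\big(nkW^{-1}+k'W|X|^2\big),\label{M1}\\
\int k'\big(Q-(n-1)|X|^2\big)&=\int k\big(S(A)-\Ric(X,X)\big),\label{M2}\\
\int k\,S(P)&\ge\int\Big((n-1)kWH+\big(k'-(n-1)k\big)Q-(K+n)k|X|^2\Big).\label{M3}
\end{align}

\begin{lemma}[flux estimate]\label{flux}
There are $\mu=\mu(n,K)\in(0,\frac14]$ and $\beta_0,C>0$, the last two depending only on $(M,g)$, with the following property. If $\beta:=\int b\le\beta_0$, then for every $L\ge1$ the solution of \eqref{eq} satisfies
\[\int\min\{v,1\}\le C\beta .\]
\end{lemma}

\begin{proof}
Let $V$ be the volume of $\{v>1\}$, and put
\[I_j=\int_{\{j<v<j+1\}}W|X|^2,\qquad \Phi=\int_{\{2<v<3\}}Q,\qquad J=\int_{\{v\le1\}}v+\int_{\{v<2\}}(W-1).\]
Since $W|X|^2\le2(W-1)$, we have $I_1\le2J$. We write $c$ for constants depending only on $n$ and $K$.

We first estimate $\Phi$. Identity \eqref{M1} with $k(s)=(1-|s-2|)_+$, together with $H>0$, gives $I_2\le I_1+nV$. Next take $k(s)=\min\{(s-2)_+,1\}$. By \eqref{M1}, $\int kH\le nV+I_2$. Since $A=B-(W^{-1}-\mu)I$, formula \eqref{shift} shows that $S(A)\le\psi+2n\mu H+n^2$. So \eqref{M2} yields
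\begin{equation}\label{Phi}
\Phi\le\beta+cV+4n\mu J .
\end{equation}

Now let $m=K+2n$. For $j=1,2$ let $k_j$ be the continuous function which equals $e^{ms}$ on $[0,j]$, is affine on $[j,j+1]$ and vanishes on $[j+1,\infty)$. We apply \eqref{M3} to $k_2$, and insert
\[S(P)=\psi+2(n-1)\mu H-n(n-1)\mu^2 .\]
The coefficient of $Q$ is nonnegative outside $\{2<v<3\}$. Therefore
\begin{equation}\label{upper}
\begin{split}
(n-1)\int k_2(W-2\mu)H\le{}&\int_{\{v\le1\}}e^{mv}\Big(n(n-1)\big((1-\mu)^2\omega(v)-\mu^2\big)+(K+n)|X|^2\Big)\\
&+c(\beta+V+\Phi).
\end{split}
\end{equation}
For the left-hand side we use $k_2\ge k_1$, which gives
\[k_2(W-2\mu)H\ge(1-2\mu)k_1H+k_2(W-1)H .\]
Since $nW^{-1}+mW|X|^2=nW+(m-n)W|X|^2$, identity \eqref{M1} implies
\[\int k_1H\ge\int_{\{v\le1\}}e^{mv}\big(n+(K+n)|X|^2\big)-e^mI_1 .\]
Since $H\ge\frac52$, and $k_2\ge e^m$ on $[1,2]$,
\[\int k_2(W-1)H\ge e^mI_1+\frac12\int_{\{v<2\}}(W-1).\]
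We substitute these bounds in \eqref{upper}. The terms with $I_1$ have a nonnegative sum. Those with $|X|^2$ may be dropped, because $(n-1)(1-2\mu)\ge1$. What remains is
\[n(n-1)(1-\mu)^2\int_{\{v\le1\}}e^{mv}\big(1-\omega(v)\big)+\int_{\{v<2\}}(W-1)\le c(\beta+V+\Phi).\]
As $1-\omega(s)\ge s/8$ on $[0,1]$, this gives $J\le c(\beta+V+\Phi)$. In view of \eqref{Phi} we can fix $\mu=\mu(n,K)$ so small that
\begin{equation}\label{J}
J\le c(\beta+V).
\end{equation}

It remains to absorb $V$. Let $z=\min\{(2v-1)_+,1\}$ and $y=\|z\|_{L^{n/(n-1)}}$. Then $V\le y^{n/(n-1)}$ and $\int(|Dz|+z)\le8J+V$. By the Sobolev inequality on $M$ and \eqref{J},
\begin{equation}\label{y}
y\le C_1\big(\beta+y^{n/(n-1)}\big),\qquad C_1=C_1(M,g).
\end{equation}
This holds, with the same $\beta$, for every solution $v_\theta$ of Lemma~\ref{exist}. The number $y$ is continuous in $\theta$ and vanishes for $\theta=0$. If $\beta>0$ is small, \eqref{y} excludes the value $y=2C_1\beta$. Hence $y\le2C_1\beta$ for $\theta=1$, and $\int\min\{v,1\}\le J+V\le C\beta$.
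\end{proof}

\begin{proof}[Proof of Theorem~\ref{spike}]
Take $\mu$ from Lemma~\ref{flux}. We may assume $\eta\le1$. Cover $E$ by finitely many balls $\Bl_{r_i}(x_i)$ with $x_i\in E$ and with $\sum r_i^{n-2}$ small, and let $U_0$ be their union. Put
\[b=4n^2\sum_ir_i^{-2}\zeta_i ,\]
where $\zeta_i\in C_c^\infty(\Bl_{3r_i}(x_i))$ takes values in $[0,1]$ and equals $1$ on $\Bl_{2r_i}(x_i)$. Then $\int b\le C\sum r_i^{n-2}$. Let $v$ be the solution of \eqref{eq}.

Suppose that $v(x)<L$ for some $x\in\Bl_{r_i}(x_i)$. Let $q=(4r_i^2-d(x_i,\cdot)^2)^{1/2}$. Its graph is half of a geodesic sphere in $\R\times M$, so $A[q]\le r_i^{-1}I$ if $r_i$ is small. Since $q$ has infinite slope at $\partial\Bl_{2r_i}(x_i)$, the function $v-q$ attains its minimum over the closed ball at an interior point. There $v\le v(x)+2r_i<L+1$ and $A[v]\le A[q]$. This gives the contradiction
\[4n^2r_i^{-2}<\psi\le(\tr B)^2\le n^2(r_i^{-1}+1)^2 .\]
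Thus $v\ge L$ on $U_0$.

Fix, independently of the cover, a smooth $\Theta\ge0$ which vanishes near $E$ and equals $3$ on a neighborhood $O$ of $M\setminus U$. If the $r_i$ are small, then $b$ vanishes near $\spt\Theta$. By Lemma~\ref{grad}, the gradient of $\min\{v,2\}$ is then bounded on $O$, independently of the cover and of $L$. If $v>\eta$ at a point of $M\setminus U$, it follows that $v\ge\eta/2$ on a ball of radius $\eta/C$. This contradicts Lemma~\ref{flux} once $\sum r_i^{n-2}$ is small enough, and the required smallness does not depend on $L$.
\end{proof}

\section{Neck and Neighborhood Theorems}\label{main}

We can now state the main results.

\begin{theorem}\label{neck}
Let $(M^n,g)$, $n\ge3$, be complete, and let $E\subset M$ be closed with $\Ha^{n-2}(E)=0$. For every open $U\supset E$ and every $\delta>0$ there is a smooth complete metric $g'$ on $M\setminus E$ such that
\begin{itemize}
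\item[(i)] $g'\ge g$, and $g'=g$ on $M\setminus U$,
\item[(ii)] $R_{g'}\ge R_g-\delta$, and
\item[(iii)] $R_{g'}(x)\to\infty$ as $x$ tends to a point of $E$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{nbhd}
Let $E$ be a compact subset of a Riemannian manifold $(M^n,g)$, $n\ge3$, with $\Ha^{n-2}(E)=0$. For every open $U\supset E$ and every $\lambda>0$ there is a compact neighborhood $\Omega\subset U$ of $E$ with smooth boundary, whose shape operator for the outward normal satisfies
\[A_{\partial\Omega}-\lambda I\in\Gamma .\]
In particular, by the Gauss equation, the mean curvature and the intrinsic scalar curvature of $\partial\Omega$ can both be made arbitrarily large.
\end{theorem}

\begin{remark}[sharpness]
Neither theorem holds under the hypothesis $\Ha^{n-2}(E)<\infty$, in any dimension $n\ge3$.

Let $M=T^{n-2}\times S^2$ be the product of a flat torus and a round sphere, and let $E=T^{n-2}\times\{\text{two points}\}$. Then $M\setminus E$ is diffeomorphic to $T^{n-1}\times\R$, which has no complete metric of positive scalar curvature \cite{GL2}.

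Next let $E$ be a flat subtorus of codimension two in a flat torus, and let $\Omega$ be a small smooth neighborhood of $E$. At a point of $\partial\Omega$ nearest to $E$, the operator $A_{\partial\Omega}$ is bounded above by the shape operator of a tube, which has rank one. So $A_{\partial\Omega}\notin\Gamma$ there.
\end{remark}

For Theorem~\ref{neck} we first make the functions of Theorem~\ref{spike} constant near $E$ and outside $U$.

\begin{lemma}\label{plateau}
Let $M$ be closed, let $E$ be compact with $\Ha^{n-2}(E)=0$, let $U\supset E$ be open and let $\tau,\ell>0$. There is a $\tau$-admissible function $w\in C_c^\infty(U)$ with $0\le w\le\ell$ and $w=\ell$ near $E$.
\end{lemma}

\begin{proof}
Let $\zeta\in C_c^\infty(U)$ take values in $[0,1]$ and equal $1$ on $E$. Constants are $\tau$-admissible, so $q=\sigma(2\zeta-1)$ is $\tau$-admissible for some $\sigma>0$. By Theorem~\ref{spike} for the metric $\tau^2g$ and Remark~\ref{reduce}, there is a $\tau$-admissible $w_0\ge0$ with $w_0>\ell$ on $E$ and $w_0\le\sigma/4$ on $\{\zeta\le\frac34\}$.

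On $\{\zeta\le\frac34\}$ replace $w_0$ by the function which Lemma~\ref{min} produces from $w_0$ and $q$, with $\eta<\sigma/8$. Nothing changes near $\{\zeta=\frac34\}$, so the result $w_1$ is smooth and $\tau$-admissible. It equals $q$ on $\{\zeta\le\frac14\}$, and $w_1\ge-\sigma$ everywhere. Thus $w_1+\sigma$ is nonnegative, is supported in $U$ and exceeds $\ell$ on $E$. Now apply Lemma~\ref{min} to $w_1+\sigma$ and the constant $\ell$, with $\eta<\min\{\sigma,\ell/2\}$.
\end{proof}

The graph of such a function need not satisfy a good lower scalar curvature bound. We correct this by a conformal factor which is concave in the height. The correction for a step of height $\ell$ costs only $O(\ell^2)$, so a long neck can be assembled from many short steps.

\begin{lemma}[finite necks]\label{finite}
Let $E$ be a compact subset of a Riemannian manifold $(M^n,g)$ with $\Ha^{n-2}(E)=0$, let $U\supset E$ be open and let $\delta,\Lambda>0$. There is a smooth metric $g'\ge g$ on $M$, equal to $g$ outside a compact subset of $U$, such that
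\begin{itemize}
\item[(1)] $R_{g'}\ge R_g-\delta$ on $M$ and $R_{g'}>\Lambda$ on $E$, and
\item[(2)] every curve from $M\setminus U$ to $E$ has $g'$-length at least $\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
By Remark~\ref{reduce} we may assume that $M$ is closed, with $-Kg\le\Ric\le Kg$ and $K\ge1$. Let $N$ be a large integer, $\ell=\Lambda/N$ and $\tau=K\ell$. Use Lemma~\ref{plateau} to choose functions $w_1,\dots,w_N$ successively, with $\spt w_1\subset U$ and with $\spt w_{i+1}$ in the interior of $\{w_i=\ell\}$. Put
\[F(t)=K\big(2\ell t-\tfrac12t^2\big),\qquad w=\sum_iw_i,\qquad f=\sum_iF(w_i),\qquad g_1=e^{2f}(g+dw^2).\]
On $[0,\ell]$ we have $\tau\le F'\le2\tau$ and $F''=-K$. Also $0\le f\le2K\Lambda\ell$. So $g_1\ge g+dw^2$, and (2) holds for $g_1$ because $w=\Lambda$ on $E$.

Near any given point, all of the $w_j$ except at most one, say $w_i$, are constant. There, with $\gamma=g+dw_i^2$,
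\[R_\gamma=R_g-2\Ric(X,X)+S(A),\qquad \Delta_\gamma w_i=-W^{-1}\tr A,\qquad |dw_i|_\gamma^2=|X|^2 .\]
The formula for a conformal change and \eqref{shift} give
\begin{align*}
e^{2f}R_{g_1}&=R_\gamma-2(n-1)\Delta_\gamma f-(n-1)(n-2)|df|_\gamma^2\\
&=R_g+S\big(A+F'W^{-1}I\big)+2(n-1)K|X|^2-2\Ric(X,X)\\
&\qquad-(n-1)F'^2\big(nW^{-2}+(n-2)|X|^2\big)\\
&\ge R_g-4n(n-1)\tau^2 .
\end{align*}
In the last step we used that $w_i$ is $\tau$-admissible and $F'\ge\tau$. Hence $R_{g_1}\ge R_g-\delta/2$ for large $N$.

Finally we raise the scalar curvature on $E$. Let $\zeta,\zeta_j\in C_c^\infty(U)$ take values in $[0,1]$ and equal $1$ near $E$, with $\spt\zeta_j$ shrinking to $E$. For a constant $a>0$, solve $(1-\Delta_{g_1})\varphi_j=a\zeta_j$. Then $\varphi_j\ge0$. Since $E$ has zero volume, the $W^{2,p}$ estimate with $p>n$ shows that $\varphi_j\to0$ in $C^1(M)$. So the metric $g'=e^{2\zeta\varphi_j}g_1\ge g_1$ has scalar curvature
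\[R_{g_1}+2(n-1)a\zeta_j+o(1),\]
uniformly on $M$ as $j\to\infty$. We choose first $a$ and then $j$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{neck}]
Let $E_1\subset E_2\subset\cdots$ be compact sets with union $E$, and let $U_i=U\cap\{d(\cdot,E_i)<1/i\}$. Starting from $g_0=g$, let $g_i$ be the metric which Lemma~\ref{finite} gives for $g_{i-1}$, $E_i$ and $U_i$, with the constants $2^{-i}\delta$ and $\Lambda=i$. This is possible because the condition $\Ha^{n-2}(E_i)=0$ does not depend on the smooth metric.

A compact subset of $M\setminus E$ meets only finitely many $U_i$. So $g'=\lim g_i$ is a smooth metric on $M\setminus E$, and it satisfies (i) and (ii). Since $R_{g'}\ge R_{g_i}-\delta$, and $R_{g_i}>i$ on a neighborhood of $E_i$, it also satisfies (iii).

Suppose that a divergent curve in $M\setminus E$ has finite $g'$-length. Then it has finite $g$-length, so it converges to a point of $E$. For all large $i$ it therefore joins $M\setminus U_i$ to $E_i$. As $g'\ge g_i$, its length is at least $i$, which is a contradiction. Thus $g'$ is complete.
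\end{proof}

\begin{proof}[Proof of Theorem~\ref{nbhd}]
We may assume that $M$ is closed and connected and that $U\ne M$. Let $\mu=\mu(n,1)$. After multiplying $g$ by a large constant we may take $K=1$, and it suffices to prove the theorem for $\lambda=\mu/2$.

Let $U_0$ be given by Theorem~\ref{spike} with $\eta=1$. Fix $\e>0$, small in terms of $g$ and $\mu$, with $3\e<\dist(E,M\setminus U_0)$. Then take an integer $L$ so large that $M$ does not contain $L-2$ points at mutual distances greater than $\e$, and let $v$ be the corresponding function. There is $j\in\{1,\dots,L-2\}$ such that
\begin{equation}\label{pigeon}
\text{every point of $\{v\le j+1\}$ is within distance $\e$ of $\{v\le j\}$.}
\end{equation}
Indeed, points violating \eqref{pigeon} for different $j$ are more than $\e$ apart. Define
\[u=\e\, e^{v-j},\qquad f(x)=\min_{y\in M}\big(d(x,y)+u(y)\big),\qquad G=\{2.1\,\e\le f\le2.7\,\e\}.\]
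Then $f\le\e$ on $M\setminus U$. Also $f\ge3\e$ on $E$, because $u\ge e^2\e$ on $U_0$. By \eqref{pigeon}, $f\le2\e$ on $\{v\le j+1\}$, so $u>e\,\e>f$ on $G$.

Let $\mathcal C$ be the compact set of pairs $(x,y)$ such that $x\in G$ and $y$ attains the minimum defining $f(x)$. For these pairs $0<d(x,y)<3\e$ and $u(y)<3\e$. Let $\Pi$ be parallel transport along the shortest geodesic from $x$ to $y$. For $z$ near $x$ put
\[\varphi_{x,y}(z)=d(z,z')+u(z'),\qquad z'=\exp_y\big(\Pi\exp_x^{-1}z\big).\]
This function is smooth in $(x,y,z)$. It satisfies $\varphi_{x,y}\ge f$, with equality at $x$.

\begin{claim}\label{support}
At the point $x$ we have $|D\varphi_{x,y}|=1$, and the restriction of $-D^2\varphi_{x,y}-\frac\mu2g$ to $\ker d\varphi_{x,y}$ lies in $\Gamma$.
\end{claim}

We finish the proof of the theorem first. Consider the differential condition
\begin{equation}\label{class}
D^2\Psi-\tfrac\mu2|D\Psi|\,g\in\Gamma_3 .
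\end{equation}
It is an open convex condition on $(D\Psi,D^2\Psi)$, and it persists when a nonnegative form is added to $D^2\Psi$. By the claim, Remark~\ref{algebra} and compactness, there is $N>0$ such that $e^{-N\varphi_{x,y}}$ satisfies \eqref{class} at $x$ for all $(x,y)\in\mathcal C$. So there is $\rho>0$ such that, for every small $\alpha>0$, each of the functions
\[\Psi_{x,y}=e^{-N\varphi_{x,y}}-\alpha\,d(x,\cdot)^2\]
satisfies \eqref{class} on $\Bl_{2\rho}(x)$.

Put $\kappa=\alpha\rho^2/4$. We have $\Psi_{x,y}\le e^{-Nf}$, with equality at $x$, and $\Psi_{x,y}\le e^{-Nf}-4\kappa$ on $\Bl_{2\rho}(x)\setminus\Bl_\rho(x)$. Choose finitely many of these functions, $\Psi_1,\dots,\Psi_l$, such that at each point of $G$ one of them is defined and exceeds $e^{-Nf}-\kappa$.

Let $\mathcal M$ be the convolution of $\max\{t_1,\dots,t_l\}$ with a product of even mollifiers supported in $[-\kappa,\kappa]$ (cf.\ \cite[Chapter I, Lemma 5.18]{D}). It is smooth and convex, and its partial derivatives are nonnegative with sum one. It lies between $\max t_i$ and $\max t_i+\kappa$, and it does not depend on variables that are more than $2\kappa$ below the maximum. Thus $\Psi=\mathcal M(\Psi_1,\dots,\Psi_l)$, with undefined entries omitted, is a smooth function near $G$. It satisfies \eqref{class} and $|\Psi-e^{-Nf}|\le\kappa$.

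If $\alpha$ is small, Sard's theorem gives a regular value $t$ of $\Psi$ with
\[e^{-2.7N\e}+\kappa<t<e^{-2.1N\e}-\kappa .\]
Then
\[\Omega=\{f\ge2.7\,\e\}\cup\{z\in G:\Psi(z)\le t\}\]
is a compact neighborhood of $E$ contained in $U$. Its boundary is the smooth hypersurface $G\cap\{\Psi=t\}$, with outward normal $D\Psi/|D\Psi|$. Restricting \eqref{class} to its tangent spaces and using Remark~\ref{algebra}, we obtain $A_{\partial\Omega}-\frac\mu2I\in\Gamma$.

\medskip
\noindent\emph{Proof of Claim~\ref{support}.}
The function $d(x,\cdot)+u$ is smooth near $y$ and has a minimum at $y$. Hence $\xi=Du(y)$ is a unit vector tangent to the geodesic from $x$ to $y$. Since $d(x,\cdot)$ is affine along this geodesic, $D^2u(\xi,\xi)\ge0$. In terms of $v$ this means that, at $y$,
\[W\ge|Dv|=\frac1u>\frac1{3\e},\qquad D^2v(\xi,\xi)\ge-|Dv|^2 .\]
As a form, $B=W^{-1}(\gamma-D^2v)-\mu\gamma$. On the $\gamma$-unit vector $\xi/W$ it takes the value
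\[W^{-1}-W^{-3}D^2v(\xi,\xi)-\mu\le2W^{-1}-\mu<0 .\]
The $\gamma$-orthogonal complement of $\xi$ is $\ker du$, and $\gamma=g$ on it. By Remark~\ref{algebra}, the restriction $B'$ of $B$ to $\ker du$ lies in $\Gamma$. On this subspace
\[-D^2u=-uD^2v=uWB'+(\mu uW-u)g\ge uWB'+(\mu-3\e)g .\]

The function $z\mapsto u(z')$ has gradient $\Pi^{-1}\xi$ and Hessian $D^2u(\Pi\,\cdot,\Pi\,\cdot)$ at $x$. Apply the first and second variation formulae for length to parallel fields along the geodesic. They show that $z\mapsto d(z,z')$ has gradient zero and Hessian at most $C\e g$ at $x$, where $C$ depends only on the curvature of $g$. The claim follows if $(C+3)\e\le\mu/2$.
\end{proof}

\end{document}
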